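\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\tq}{\mathbf{t}}
\newcommand{\aq}{\mathbf{a}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\qdim}{\mathrm{qdim}}
\newcommand{\SB}{\mathcal{S}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LH}{\mathcal{H}}
\newcommand{\tPhi}{\widetilde{\Phi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
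\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\begin{document}

\title[Homology for links in lens spaces]{HOMFLYPT and $\mathfrak{gl}_N$ homology for links in lens spaces via type $\mathsf{A}$ Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend HOMFLYPT homology and $\mathfrak{gl}_N$ homology to links in the lens spaces $L(p,r)$. For prime $p$ we obtain theories over $\F_p$, with homological grading in $\Z/2$, that have skein exact sequences, restrict to the usual theories for links in a ball and, for $N=2$, categorify the Kauffman bracket skein module. The construction rests on a Markov theorem for lens spaces, and on a cyclic symmetry of the Hochschild cohomology of Soergel bimodules to which full twists have been glued.
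\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Jones and HOMFLYPT polynomials are determined by skein relations, and these relations make sense in any oriented $3$-manifold. Lens spaces are the basic closed examples. Hoste--Przytycki \cite{HP} showed that the Kauffman bracket skein module of $L(p,r)$ is free of rank $\lfloor p/2\rfloor+1$, and Cornwell \cite{Co} constructed HOMFLYPT polynomials for links in $L(p,r)$.

The categorifications of these polynomials by Khovanov \cite{Kh1} and Khovanov--Rozansky \cite{KR1,KR2} depend on link diagrams, and extending them to other $3$-manifolds is a long-standing problem. Asaeda--Przytycki--Sikora \cite{APS} treated interval bundles over surfaces. Their homology has skein exact sequences and categorifies the skein module, meaning that its Euler characteristic determines the skein class of a link. There are also versions of Khovanov homology for $\mathbb{RP}^3=L(2,1)$, see \cite{APS,Ga,MW,Ru}, and for connected sums of $S^1\times S^2$, see \cite{Roz,Wi}, while the skein lasagna modules of \cite{MWW} require the choice of a $4$-manifold. For lens spaces with $p\geq3$, Boozer \cite{Bo} has proposed a conjectural symplectic approach, but to our knowledge no categorification of the skein module has been constructed. Nor do we know of a version of HOMFLYPT homology for any $p\geq2$.

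In this paper, we solve the problem for all lens spaces of prime order. Let $N\in\{1,2,\dots,\infty\}$, where $N=\infty$ refers to the HOMFLYPT theory. For prime $p$, we assign to a link $\ell\subset L(p,r)$ a graded $\F_p$-vector space $\LH_N(\ell)$, whose homological grading takes values in $\Z/2$. It has the following properties.
\begin{itemize}
\item It is an isotopy invariant, finite-dimensional for $N<\infty$, and it satisfies the Khovanov--Rozansky skein exact sequences (Theorems \ref{thm:invariance} and \ref{thm:tate}).
\item For links in a ball, it is the usual $\mathfrak{gl}_N$ or HOMFLYPT homology with coefficients in $\F_p$ (Theorem \ref{thm:tate}).
\item Its Euler characteristic satisfies the HOMFLYPT skein relation, and is given by an explicit character formula (Theorem \ref{thm:euler}).
\item For $N=2$, this Euler characteristic determines the class of $\ell$ in the Kauffman bracket skein module of $L(p,r)$, up to the usual framing factor (Theorem \ref{thm:skein}).
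\end{itemize}
For arbitrary $p$, we obtain a complex of $\Z[\Z/p]$-modules, with an integral homological grading, that is a link invariant and whose character is given by the same formula.

\subsection{An outline of the construction}

Our construction resembles the one that Rose--Tubbenhauer \cite{RT} introduced for links in handlebodies. They present links by braids and assign Rouquier complexes to these, as in \cite{Kh2}. Before taking Hochschild cohomology, they glue on a further object, a merge-split bimodule, which accounts for the topology of the ambient manifold. Invariance under the relevant Markov moves is then checked with partial Hochschild traces.

For a lens space, the object to glue on is a power of the full twist $\Delta^2$. Indeed, every link in $L(p,r)$ is the closure of a braid $\beta$, and its lift to $S^3$ is the closure of $\beta^p\Delta^{2r}$. We are thus led to the functor
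\begin{gather}\label{eq:intro}
\Phi(X_1,\dots,X_p)=\HH\big(X_1\cdots X_p\,F_{\Delta^{2r}}\big)
\end{gather}
in $p$ Soergel bimodules, where $F$ denotes the Rouquier complex. We proceed in three steps.
\begin{itemize}
\item By evaluating on merge-split bimodules, we show that $\Phi$ is rigid: it has no negative self-extensions, and its only endomorphisms are scalars.
\item Rigidity implies that $\Phi$ carries an essentially unique action of $\Z/p$ rotating its inputs. By uniqueness, the isomorphisms that partial traces provide for the Markov moves of $L(p,r)$ are automatically equivariant.
\item The assignment $X\mapsto\Phi(X,\dots,X)$ is not additive. For prime $p$, it becomes exact on taking Tate cohomology, which gives the skein exact sequences.
\end{itemize}

\subsection{A digression on periodic links}

A link in $S^3$ that is symmetric under a rotation has a symmetric diagram, and hence an equivariant Khovanov complex \cite{Po}. Localization theorems relate this complex to the annular homology of the quotient link \cite{BPS,SZ}, and Lipshitz--Treumann \cite{LT} prove similar results for the Hochschild homology of the square of a bimodule. We turn such a statement into a definition. The difficulty is that a free action of $\Z/p$, for $p\geq3$, preserves no projection sphere, so there is no evident action on any chain complex.

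Two general principles that we use are not new. Descent for complexes without negative self-extensions goes back to \cite[Section 3.2]{BBD}, and the exactness of the Tate construction on $p$th tensor powers is classical, see e.g.\ \cite[Section III.1]{NS}. Moreover, the decategorified computation behind Theorem \ref{thm:skein} is closely related to work of Gilmer \cite{Gi}, who showed that quantum invariants determine the skein class of a link in a lens space of prime order.

\subsection{Outlook}

Our results leave the following open.
\begin{itemize}
\item \textbf{Composite order.} For composite $p$, we have an invariant and its character formula, but no skein exact sequences.
\item \textbf{Gradings and coefficients.} We do not know whether $\LH_N$ can be refined to have an integral homological grading, or other coefficients. For $N>2$, we do not claim that its Euler characteristic recovers the whole skein class.
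\end{itemize}

\subsection{Conventions}

\begin{convention}
We fix coprime integers $p\geq2$ and $r$, and a cyclic group $G=\langle g\rangle$ of order $p$. The number $p$ is prime only where stated. Links are oriented and non-empty.
\end{convention}

\begin{convention}
We work over $\Z$. There are three gradings: the internal degree $\qq$, the homological degree $\tq$, which differentials raise by one, and the Hochschild degree $\aq$. The same letters denote upward shifts, and $q,a$ are the variables recording $\qq,\aq$ in graded dimensions and traces.
\end{convention}

\section{Links and braids in lens spaces}

In this section we describe links in $L(p,r)$ by classical braids.

\subsection{Topological preliminaries}

Let $g$ act on $S^3\subset\mathbb{C}^2$ by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^rz_2)$, where $\zeta=e^{2\pi i/p}$, and set $L(p,r):=S^3/G$. Links in $L(p,r)$ up to isotopy are the same as $G$-invariant links in $S^3$ up to equivariant isotopy. The complement of the \emph{axis} $\{z_1=0\}$ has coordinates $(\theta,z)=(\arg z_1,z_2)$, with $z$ in the open unit disk. Its \emph{pages} are the level sets of $\theta$.

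Let $\Br(n)$ be the braid group, generated by counterclockwise half twists $\sigma_i$, with full twist $\Delta_n^2$. Represent $\beta\in\Br(n)$ by a family $b(\theta)$ of configurations in the disk with period $2\pi/p$. Then $\theta\mapsto e^{ir\theta}b(\theta)$ is a $G$-invariant closed braid, namely the classical closure of $\beta^p\Delta_n^{2r}$, cf.\ \cite{Ch}. We denote its image in $L(p,r)$ by $\overline{\beta}$. Conversely, passing to the \emph{rotating frame} $z\mapsto e^{-ir\theta}z$ shows that invariant closed braids, up to equivariant braid isotopy, correspond to conjugacy classes of braids.

For $n\geq1$, define
\begin{gather}
\rho:=(\sigma_n\cdots\sigma_1)(\sigma_1\cdots\sigma_{n+p-1})\in\Br(n+p).
\end{gather}
Place the first $n$ points in a central disk, and space the remaining $p$ points equally on a circle around it, so that $\sigma_n$ is the half twist along a radial arc. Then $\rho$ rotates this circle by $2\pi/p$. (In the language of \cite{RT}, it is a genus one handlebody braid whose core has been replaced by $n$ strands.) In particular,
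\begin{gather}\label{eq:rho}
\rho\text{ commutes with }\Br(n)\quad\&\quad\rho^p=\Delta_{n+p}^2\Delta_n^{-2}.
\end{gather}

\begin{lemma}\label{lem:bands}
Let $j\in\Z$ have residue $k\in\{0,\dots,p-1\}$ modulo $p$. Then $\rho^j\sigma_n\rho^{-j}=\gamma\sigma_{n+k}\gamma^{-1}$ for some $\gamma\in\Br(n+k)$.
\end{lemma}

\begin{proof}
By \eqref{eq:rho}, conjugation by $\rho^p$ equals conjugation by $\Delta_n^{-2}$, so we may assume $j=k$. Now induct on $k$. Conjugation by $\sigma_1\cdots\sigma_{n+p-1}$ sends $\sigma_i$ to $\sigma_{i+1}$ for $i\leq n+p-2$, and $\sigma_n\cdots\sigma_1$ lies in $\Br(n+1)$.
\end{proof}

\subsection{The theorems of Alexander and Markov}

Markov theorems for open books and for surgery presentations can be found in \cite{Sk} and \cite{DL}. We deduce the version that we need from work of Baker--Grigsby, following the treatment of $S^3$ in \cite{NT}.

\begin{theorem}\label{thm:markov}
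Every link in $L(p,r)$ is isotopic to some $\overline{\beta}$. Two braids have isotopic closures in $L(p,r)$ if and only if they are related by conjugations and the stabilizations
\begin{gather}\label{eq:stab}
\beta\in\Br(n)\quad\longleftrightarrow\quad\beta\,\sigma_n^{\pm1}\rho^{-r}\in\Br(n+p).
\end{gather}
\end{theorem}

\begin{proof}
A classical stabilization joins a closed braid to a small meridian of the axis, by a half-twisted band along an arc in a page. The translates of such an arc lie in different pages and end at different points of the axis. Hence we can stabilize an invariant closed braid along all of them at once. The $p$ new strands have constant $z$ and are equally spaced near the unit circle, so in the rotating frame they turn by $-2\pi r/p$ per period. After an equivariant braid isotopy, the old strands stay in a central disk and the arc is radial. Thus, up to conjugation, these equivariant stabilizations are exactly the moves \eqref{eq:stab}. In particular, these moves preserve the link.

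A grid diagram for $L(p,r)$ is a $G$-invariant grid diagram on the torus $|z_1|=|z_2|$, with rows $\theta=\mathrm{const}$ and columns $\arg z_2=\mathrm{const}$. The associated link joins the two markings of each row inside the disk that the row bounds in $\{|z_2|\leq|z_1|\}$. It joins those of each column inside the disk that the column bounds in $\{|z_1|\leq|z_2|\}$. By \cite{BG}, every link in $L(p,r)$ arises in this way, and two diagrams give isotopic links if and only if they are related by translations and by $G$-orbits of the classical grid moves. These are the commutations of adjacent, non-interleaving rows or columns, and the (de)stabilizations.

Each column disk meets the axis in its center. Choose the arc in it so that $\theta$ increases along the arc, by at most one turn, and tilt the arcs in the rows slightly. This gives an invariant closed braid, proving the first claim. We now consider the grid moves.

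Translations are braid isotopies. So are row commutations, since the two row arcs have disjoint projections to the $z$-plane. A grid stabilization creates a column with adjacent markings. Its arc is either short, which is a braid isotopy, or an almost full circle around the axis, which is a braid stabilization.

A column commutation takes place in a ball $U$, a thin neighborhood of two column disks, whose translates are pairwise disjoint. It therefore suffices to realize it by braid isotopies and (de)stabilizations within $U$, and to repeat these in each translate. The two arcs cover intervals of $\theta$-values with non-interleaving endpoints. If these intervals are disjoint or nested, then the arcs can be given disjoint projections to the $z_1$-plane, and the commutation is a braid isotopy. Otherwise, the projections cross twice and bound a bigon around the axis, and the commutation switches both crossings. This is an exchange move $x\sigma y\sigma^{-1}\rightsquigarrow x\sigma^{-1}y\sigma$, where $\sigma$ is the generator involving the strand nearest to the axis, and $x,y$ do not involve that strand. Let $\tau$ be the generator added by a stabilization, which commutes with $x$ and $y$. As in \cite{NT}, the exchange move factors as
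\begin{gather}
x\sigma y\sigma^{-1}\rightsquigarrow x\sigma y\,\sigma^{-2}\tau\sigma
=x\sigma y\,\tau\sigma\tau^{-2}
\sim x\,\tau^{-2}\sigma\tau\,y\sigma
=x\,\sigma\tau\sigma^{-2}\,y\sigma
\rightsquigarrow x\sigma^{-1}y\sigma.
\end{gather}
All steps take place near the bigon, hence within $U$.
\end{proof}

\section{Type \texorpdfstring{$\mathsf{A}$}{A} Soergel bimodules and their traces}

The material in this section is essentially known, see \cite{Ho,Kh2,Kr,Ra,Ro}. We include the short proofs because we need integral and natural versions of the statements.

\subsection{A reminder on Rouquier complexes}

Let $R=R_n=\Z[x_1,\dots,x_n]$ with $\deg x_i=\qq^2$, let $W$ be the symmetric group, and let $B_i=R\otimes_{R^{s_i}}R$. We write $\otimes_R$ as concatenation. Let $\SB_n$ be the category of finite sums of shifts of products of the $B_i$, with all homogeneous bimodule maps. We regard objects of $\SB_n$ as objects of $\SB_{n+1}$ by adjoining a variable.

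Let $\mu\colon B_i\to R$ be multiplication, and define $\iota\colon R\to\qq^{-2}B_i$ by $1\mapsto x_i\otimes1-1\otimes x_{i+1}$. Set
\begin{gather}
F_i=\big(\tq^{-1}B_i\xrightarrow{\mu}R\big)\quad\&\quad F_i^{-1}=\big(R\xrightarrow{\iota}\tq\qq^{-2}B_i\big).
\end{gather}
Up to homotopy equivalence, these complexes are mutually inverse and satisfy the braid relations, so every braid $\gamma$ has a Rouquier complex $F_\gamma$. Moreover, distant $B_i$ commute, and up to shifts
\begin{gather}\label{eq:hecke}
B_iB_i\cong B_i\oplus B_i\quad\&\quad B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i.
\end{gather}
See \cite{Ro}, and \cite{EK,Kr} for integer coefficients. As a complex of bimodules, $F_\gamma$ is quasi-isomorphic to a shift of the bimodule $R_\gamma$, which is $R$ with one action twisted by the permutation of $\gamma$.

\begin{lemma}\label{lem:slide}
Suppose that $\gamma\sigma_i\gamma^{-1}$ is a standard generator for each $i$ in a set $I$. For products $X$ of the $B_i$ with $i\in I$, there are isomorphisms $F_\gamma XF_{\gamma^{-1}}\simeq R_\gamma XR_{\gamma^{-1}}$ in the homotopy category, natural in $X$.
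\end{lemma}

The right-hand side is just $X$ with its variables renamed.

\begin{proof}
The group of degree zero morphisms $R\to F_i$ in the homotopy category is infinite cyclic. It is generated by the inclusion, whose cone is a shift of $B_i$. If $\gamma\sigma_i\gamma^{-1}=\sigma_j$, then conjugation by $F_\gamma$ is an autoequivalence that takes this generator to a generator $R\to F_j$. Hence it takes $B_i$ to $B_j$. It follows that $F_\gamma XF_{\gamma^{-1}}$ is homotopy equivalent to a bimodule in $\tq$-degree zero, and so is canonically isomorphic in the homotopy category to its zeroth cohomology. All bimodules involved are free on both sides, so this cohomology is naturally $R_\gamma XR_{\gamma^{-1}}$.
\end{proof}

\subsection{Hochschild cohomology and partial traces}

Write $x_i$ and $x_i'$ for the left and right actions on $X\in\SB_n$. The Hochschild cohomology $\HH(X)$ is the cohomology of
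\begin{gather}
\Big(X\otimes{\textstyle\bigwedge}[\xi_1,\dots,\xi_n],\ {\textstyle\sum_i}(x_i-x_i')\xi_i\Big),\qquad\deg\xi_i=\aq\qq^{-2}.
\end{gather}
We apply $\HH$ to complexes term by term. For $f\in R^W$, write $f(x)-f(x')=\sum_if_i(x,x')(x_i-x_i')$. Since $f$ acts centrally on $X$, the operator $\sum_if_i\,\partial/\partial\xi_i$ induces a natural operator $D_f$ on $\HH(X)$. Different choices of the $f_i$ differ by Koszul relations and give homotopic operators. The $D_f$ square to zero and anticommute, and $f\mapsto D_f$ is a derivation.

There is a natural isomorphism
\begin{gather}\label{eq:cyclic}
\HH(XY)\cong\HH(YX)
\end{gather}
that commutes with $R^W$ and with all $D_f$. Indeed, up to a common shift, both sides are computed by the Koszul complex on $X\otimes_\Z Y$ with one set of odd variables for each of the two junctions. There, $D_f$ acts as the sum of the operators for the two junctions.

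The next lemma is the uncolored partial trace computation from \cite[Section 3]{Ho} and \cite[Section 4]{RT}.

\begin{lemma}\label{lem:partial}
For $X\in\SB_n$, there are natural quasi-isomorphisms
\begin{gather}
\HH(X)\to\HH(XF_n)\quad\&\quad\HH(XF_n^{-1})\to\tq\aq\qq^{-4}\,\HH(X),
\end{gather}
where $\HH(X)$ is taken over $R_n$. They commute with $D_f$ for all power sums $f$.
\end{lemma}

\begin{proof}
Put $y=x_{n+1}$, $\xi=\xi_{n+1}$, $c=x_n-y$ and $H=\HH(X)$, and omit shifts. We have $\HH(X[y])=H[y]\oplus H[y]\xi$. On $XB_n$, the kernel and the cokernel of $y-y'$ are identified with $X[y]$ by $\iota$ and $\mu$, respectively. This gives a long exact sequence, with an $R_{n+1}$-linear connecting map $\partial\colon H[y]\xi\to H[y]$. Comparing with $X[y]$ via $\iota$, and using $\mu\iota=c$, we find $\partial c=0$. As $c$ is injective on $H[y]$, we get $\partial=0$. So there is an exact sequence
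\begin{gather}\label{eq:ses}
0\to H[y]\to\HH(XB_n)\to H[y]\xi\to0.
\end{gather}
On the submodule and the quotient, $\mu$ induces $c$ and $1$, while $\iota$ induces $1$ and $c$. Hence both maps are injective on $\HH$, with cokernel $H[y]/c\cong H$.

The first quasi-isomorphism is now the inclusion $H\to\HH(X[y])$. The second applies $\mu$, takes the coefficient of $\xi$ (written on the right), and sets $y=x_n$. For a power sum, $D_f$ acts on $\HH(X[y])$ as the corresponding operator on $H$ plus a multiple of $\partial/\partial\xi$. So both maps commute with $D_f$.
\end{proof}

\begin{lemma}\label{lem:torsion}
For all $X\in\SB_n$, the $R$-module $\HH(X)$ is torsion-free.
\end{lemma}

\begin{proof}
We use the following normal form:
\begin{itemize}
\item[$(*)$] A non-empty product of $B_1,\dots,B_n$ is a summand of a sum of shifts of non-empty products that contain $B_n$ at most once.
\end{itemize}
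Indeed, by induction on $n$, we may assume that there is at most one $B_{n-1}$ between two consecutive $B_n$. Then \eqref{eq:hecke} lowers the number of factors $B_n$.

Being torsion-free over $R$ is equivalent to being torsion-free over $R^W$, so it is preserved by \eqref{eq:cyclic}. By $(*)$, the step from $n$ to $n+1$ therefore reduces to the bimodules $X[y]$ and $XB_n$ with $X\in\SB_n$. In both cases, $\HH$ is an extension of two copies of $\HH(X)[y]$.
\end{proof}

\subsection{The \texorpdfstring{$\mathfrak{gl}_N$}{gl(N)} differentials}

Let $f$ be the $(k+1)$st power sum. Its derivatives with respect to the elementary symmetric functions are $\partial f/\partial e_j=\pm(k+1)h_{k+1-j}$. By Lemma \ref{lem:torsion}, we can thus define
\begin{gather}
d_k:=\tfrac{1}{k+1}D_f\quad\text{of degree }\aq^{-1}\qq^{2k+2},\qquad k\geq0.
\end{gather}
This makes $\HH(X)$ a module over $\Lambda:=\bigwedge[d_0,d_1,\dots]$, and the maps in \eqref{eq:cyclic} and Lemma \ref{lem:partial} are $\Lambda$-linear. On $\HH(R)$ we have $d_k=\sum_ix_i^k\,\partial/\partial\xi_i$.

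Let $C$ be a complex of $\aq\qq$-graded $\Lambda$-modules, bounded in the degrees $\tq$ and $\aq$. We write $\Tot_\infty C$ for the complex obtained by lowering the $\tq$-degree by $j$ on the part of $\aq$-degree $j$. For $N<\infty$, we obtain $\Tot_NC$ from this by adding $d_N$ to the differential, with the usual sign, and setting $\aq=\qq^{2N+2}$. These functors preserve quasi-isomorphisms.

If $\gamma\in\Br(n)$ has exponent sum $e$, then
\begin{gather}\label{eq:classical}
(\aq\qq^{-4})^{(e-n)/2}\,\Tot_N\HH(F_\gamma)
\end{gather}
computes, over $\Q$ and up to grading conventions, the HOMFLYPT homology \cite{Kh2} or the $\mathfrak{gl}_N$ homology \cite[Section 5]{Ra} of the closure of $\gamma$ in $S^3$. We use \eqref{eq:classical} as the definition of these theories for other coefficients.

\begin{lemma}\label{lem:gl1}
The cohomology of $\Tot_1\HH(R)$ is $\Z$, in degree zero. If $X$ is a non-empty product of the $B_i$, then $\Tot_1\HH(X)$ is acyclic.
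\end{lemma}

\begin{proof}
The $d_1$-complex $\HH(X[y])$ is the tensor product of $\HH(X)$ with the Koszul complex of $y$. So the inclusion $\HH(X)\to\HH(X[y])$ is a quasi-isomorphism for $d_1$. By Lemma \ref{lem:partial}, its cokernel is $\HH(XB_n)$, which is therefore acyclic. Now induct, using $(*)$ and \eqref{eq:cyclic}.
\end{proof}

\section{Cyclic symmetry in the presence of full twists}

We now construct the action of $G$ on the functor \eqref{eq:intro}.

\subsection{Functors in several bimodules}

A \emph{$k$-module} on $\SB_n$ is a multilinear functor $M(X_1,\dots,X_k)$ from $\SB_n^k$ to $\aq\qq$-graded $\Lambda$-modules that respects $\qq$-degrees. The $k$-modules form an abelian category with enough projectives, and the projectives take values in free abelian groups. Let $\DD$ be the derived category of those complexes of $k$-modules whose cohomology is bounded in the degrees $\tq$ and $\aq$. Morphisms in $\DD$ have degree zero. Since we can truncate in both degrees, we may and will represent objects and morphisms of $\DD$ using bounded complexes.

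We evaluate $M\in\DD$ on bounded complexes over $\SB_n$ by forming total complexes. For such complexes $E$ and $E'$, the substitution $X_i\mapsto EX_iE'$ is an endofunctor of $\DD$. Up to isomorphism, it depends only on the homotopy types of $E$ and $E'$. For Rouquier complexes, it is therefore an equivalence.

\begin{definition}
For $M\in\DD$, let $\varepsilon(M)$ be the cohomology of $\Tot_1M(R,\dots,R)$. We call $M$ \emph{rigid} if $\varepsilon(M)\cong\Z$, if $\Hom_\DD(M,M)=\Z\cdot\mathrm{id}$, and if $\Hom_\DD(M,M[i])=0$ for $i<0$.
\end{definition}

\begin{proposition}\label{prop:rigid}
For $k\geq1$ and $\gamma\in\Br(n)$, the complex of $k$-modules $\HH(X_1\cdots X_kF_\gamma)$ is rigid. So is the $k$-module $\HH(X_1)\otimes_\Z\dots\otimes_\Z\HH(X_k)$.
\end{proposition}

\begin{proof}
The complex $F_\gamma$ has exactly one summand $R$, and all its other summands are non-empty products of the $B_i$. So the condition on $\varepsilon$ follows from Lemma \ref{lem:gl1}. For the other two conditions, we may assume $\gamma=1$, since substitution is an equivalence. We then have a single module, which has no negative self-extensions.

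Let $f$ be an endomorphism of this module. By Lemma \ref{lem:torsion}, it suffices to show that $f$ is a scalar after tensoring with $\Q$. (The scalar is then an integer, since $f$ preserves $\HH^0(R)=R$.) We may also extend $f$ to direct summands, so that it is defined on all Soergel bimodules. Among these is the merge-split bimodule
\begin{gather}
B=R\otimes_{R^W}R.
\end{gather}
By naturality, $f$ commutes with multiplication by polynomials on either side of each input. Under these operators, the top Hochschild group $\HH^n(B\cdots B)$ is generated by the class of $1\otimes\dots\otimes1$, which spans its lowest $\qq$-degree. So $f$ acts on this group as a scalar, and after subtracting the scalar we may assume that it acts as zero. We claim that now $f=0$.

Let $K$ and $L$ be the fraction fields of $R^W$ and $R$. Every Soergel bimodule $X$ is a module over the ring $B$, and $B\otimes_{R^W}K=\prod_{w\in W}L_w$ is semisimple, where $L_w$ is $L$ with one action twisted by $w$. Clearing denominators, we see that $h\cdot\mathrm{id}_X$ factors through a sum of shifts of $B$, for some non-zero $h\in R^W$. Naturality and Lemma \ref{lem:torsion} now show that $f$ vanishes on $\HH^n(X_1\cdots X_k)$ for all inputs.

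Next, $\HH(L_w)=0$ for $w\neq1$. So $\HH(X_1\cdots X_k)\otimes_{R^W}K$ is a sum of copies of $L\otimes\bigwedge[\xi_1,\dots,\xi_n]$. On each copy, $d_0,\dots,d_{n-1}$ have the same $L$-span as the $\partial/\partial\xi_i$, by the Vandermonde determinant. Hence the localized module is generated over $L\otimes\Lambda$ by its top Hochschild degree. As $f$ is $\Lambda$-linear, it vanishes after localization, and so $f=0$ by Lemma \ref{lem:torsion}.

The second module equals $\HH(X_1\otimes_\Z\dots\otimes_\Z X_k)$, taken over $R_{kn}$, by the K\"unneth formula. The same proof applies to it, with $(R^W)^{\otimes k}$ in place of $R^W$.
\end{proof}

\subsection{Equivariant lifts}

For a $p$-module $M$, put $(g^*M)(X_1,\dots,X_p):=M(X_p,X_1,\dots,X_{p-1})$. An \emph{equivariant} $p$-module is one equipped with an isomorphism $g\colon M\to g^*M$ whose $p$-fold composite is the identity. Let $\DD_G$ be the corresponding derived category. If $M\in\DD_G$ and $X$ is a bounded complex over $\SB_n$, then $G$ acts on the complex $M(X,\dots,X)$, with Koszul signs. In particular, it acts on $\varepsilon(M)$. We call $M$ \emph{normalized} if this last action is trivial.

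\begin{lemma}\label{lem:lift}
Let $M\in\DD$ be rigid with $g^*M\cong M$. Then $M$ is the image of a normalized object of $\DD_G$, and this object is unique up to isomorphism.
\end{lemma}

\begin{proof}
Choose an isomorphism $\phi\colon M\to g^*M$, with its sign fixed so that it induces the identity of $\varepsilon(M)=\varepsilon(g^*M)$. Its $p$-fold composite is a scalar that acts as $1$ on $\varepsilon(M)$, hence is the identity.

Let $P\to M$ be a projective resolution, and let $T=\bigoplus_{j\in\Z/p}(g^j)^*P$ be the induced equivariant complex. Let $E$ be the truncation $\tau_{\leq0}$ of the dg algebra of equivariant endomorphisms of $T$. For $i\leq0$, adjunction gives
\begin{gather}
H^i(E)={\textstyle\bigoplus_j}\Hom_\DD\big(M,(g^j)^*M[i]\big).
\end{gather}
So $E\to H^0(E)=\Z[\phi]/(\phi^p-1)$ is a quasi-isomorphism. Make $\Z$ an $E$-module via $\phi\mapsto1$, and form the equivariant complex $\widetilde M:=\Z\otimes_E^{\mathsf L}T$. The action map $E\otimes_\Z P\to T$ is an $E$-linear quasi-isomorphism of non-equivariant complexes, because the powers of $\phi$ identify the cohomology of $P$ with that of the $p$ summands of $T$. Hence $\widetilde M\cong M$ in $\DD$. Finally, $G$ acts on $\varepsilon(\widetilde M)\cong\Z$ by a character, and twisting by this character makes $\widetilde M$ normalized.

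Now let $M_1$ and $M_2$ be two normalized lifts. In the spectral sequence
\begin{gather}
H^i\big(G;\Hom_\DD(M_1,M_2[j])\big)\Longrightarrow\Hom_{\DD_G}(M_1,M_2[i+j]),
\end{gather}
the terms with $j<0$ vanish. So $\Hom_{\DD_G}(M_1,M_2)=\Hom_\DD(M_1,M_2)^G$. The group $\Hom_\DD(M_1,M_2)\cong\Z$ is detected by $\varepsilon$, so $G$ acts trivially on it. Its generator therefore lifts to an isomorphism in $\DD_G$.
\end{proof}

We apply this to the rigid complex
\begin{gather}
\Phi_n(X_1,\dots,X_p):=\HH(X_1\cdots X_pZ_n),\qquad Z_n:=F_{\Delta_n^{2r}}.
\end{gather}

\begin{remark}\label{rem:recognize}
An object of $\DD$ with cohomology in a single $\tq$-degree is isomorphic to its cohomology. So, to prove $M\cong\Phi_n$, it suffices to identify the cohomology of $M(X_1,\dots,X_{p-1},X_pZ_n^{-1})$ with $\HH(X_1\cdots X_p)$, naturally and $\Lambda$-linearly. For this purpose, equivalences that are natural up to homotopy are enough.
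\end{remark}

For example, Lemma \ref{lem:slide} and \eqref{eq:cyclic} give
$\HH(X_pZ_n^{-1}X_1\cdots X_{p-1}Z_n)\simeq\HH(X_1\cdots X_p)$. Hence $g^*\Phi_n\cong\Phi_n$.

\begin{definition}
We let $\tPhi_n\in\DD_G$ be the normalized lift of $\Phi_n$.
\end{definition}

\begin{lemma}\label{lem:normalized}
For Rouquier complexes $E$ and $E'$, the equivariant complex $\tPhi_n(EX_1E',\dots,EX_pE')$ is normalized.
\end{lemma}

\begin{proof}
Filter $\Tot_1\tPhi_n(EE',\dots,EE')$ by the total $\tq$-degree of the inputs. By Lemma \ref{lem:gl1}, the only summand of the associated graded complex that is not acyclic is $\Tot_1\tPhi_n(R,\dots,R)$. These inputs have $\tq$-degree zero, so no Koszul sign appears.
\end{proof}

\section{Homology for links in lens spaces}

In this section we define our invariants and prove Theorems \ref{thm:invariance}, \ref{thm:tate}, \ref{thm:euler} and \ref{thm:skein}, which are the main results.

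\subsection{The equivariant complex of a link}

For $\beta\in\Br(n)$ with exponent sum $e$, let $\tilde e:=pe+rn(n-1)$ be the exponent sum of $\beta^p\Delta_n^{2r}$.

\begin{definition}
We define a complex of graded $\Z G$-modules
\begin{gather}\label{eq:def}
C_N(\beta):=(\aq\qq^{-4})^{(\tilde e-n)/2}\,\Tot_N\tPhi_n(F_\beta,\dots,F_\beta).
\end{gather}
Its \emph{character} is $P_N(\beta):=\sum_i(-1)^i\,\tr\big(g\mid H^i(C_N(\beta))\otimes\Q\big)$, where traces are graded.
\end{definition}

If we forget the action, then $C_N(\beta)$ is quasi-isomorphic to the complex \eqref{eq:classical} for the lift of $\overline{\beta}$ to $S^3$.

\begin{theorem}\label{thm:invariance}
In the derived category of graded $\Z G$-modules, the isomorphism class of $C_N(\beta)$ is an invariant of the link $\overline{\beta}\subset L(p,r)$.
\end{theorem}

The proof occupies the rest of this subsection. It is based on two lemmas, one for each Markov move.

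\begin{lemma}\label{lem:conj}
For $\gamma\in\Br(n)$, we have $\tPhi_n(F_\gamma X_1F_{\gamma^{-1}},\dots,F_\gamma X_pF_{\gamma^{-1}})\cong\tPhi_n$ in $\DD_G$.
\end{lemma}

\begin{proof}
In $\DD$, we cancel adjacent Rouquier complexes and apply \eqref{eq:cyclic}. The left-hand side becomes $\HH(X_1\cdots X_pF_{\gamma^{-1}}Z_nF_\gamma)\cong\Phi_n$. Now use Lemmas \ref{lem:normalized} and \ref{lem:lift}.
\end{proof}

\begin{lemma}\label{lem:stab}
Let $E_\pm$ be the Rouquier complex of $\sigma_n^{\pm1}\rho^{-r}$. For $X_i\in\SB_n$, put $M_\pm(X_1,\dots,X_p):=\tPhi_{n+p}(X_1E_\pm,\dots,X_pE_\pm)$. Then, in $\DD_G$,
\begin{gather}
M_+\cong\tPhi_n\quad\&\quad M_-\cong(\tq\aq\qq^{-4})^p\,\tPhi_n.
\end{gather}
\end{lemma}

\begin{proof}
All four objects are normalized, by Lemma \ref{lem:normalized}. So, by Lemma \ref{lem:lift}, it suffices to find isomorphisms in $\DD$, and for this we use Remark \ref{rem:recognize}.

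Let $A_j$ be the Rouquier complex of $\rho^{-jr}\sigma_n^{\pm1}\rho^{jr}$. By Lemma \ref{lem:slide} and \eqref{eq:rho}, we can move all factors $F_{\rho^{-r}}$ to the right, naturally in the $X_i$. There they combine with $Z_{n+p}$ to give $Z_n$. Thus $M_\pm(X_1,\dots,X_pZ_n^{-1})$ has the same cohomology as
\begin{gather}\label{eq:bands}
\HH\big(X_1A_0\,X_2A_1\cdots X_pZ_n^{-1}A_{p-1}\,Z_n\big).
\end{gather}
As $r$ is prime to $p$, the numbers $-jr$ run through all residues $k$ modulo $p$. By Lemma \ref{lem:bands}, the factor $A_j$ with residue $k$ has the form $F_\gamma F_{n+k}^{\pm1}F_{\gamma^{-1}}$ with $\gamma\in\Br(n+k)$.

So the last strand takes part in exactly one crossing, which lies in the factor with $k=p-1$. We remove this strand using \eqref{eq:cyclic} and Lemma \ref{lem:partial}, which extend to bounded complexes by naturality. What remains of that factor is $F_\gamma F_{\gamma^{-1}}\simeq R$. We repeat this for $k=p-2,\dots,0$. This identifies the cohomology of \eqref{eq:bands} with $\HH(X_1\cdots X_p)$, shifted by $(\tq\aq\qq^{-4})^p$ in the negative case. Every step is natural and $\Lambda$-linear.
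\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
A homotopy equivalence $f$ of complexes over $\SB_n$ induces an equivariant quasi-isomorphism $\tPhi_n(f,\dots,f)$. So $C_N(\beta)$ does not depend on the choice of braid word. Conjugation is covered by Lemma \ref{lem:conj}. By \eqref{eq:rho}, the move \eqref{eq:stab} replaces $(\tilde e,n)$ with $(\tilde e\pm p,n+p)$. Since $\Tot_N$ turns $\tq\aq\qq^{-4}$ into $\aq\qq^{-4}$, the prefactor in \eqref{eq:def} cancels the shifts in Lemma \ref{lem:stab}. We conclude by Theorem \ref{thm:markov}.
\end{proof}

\subsection{Lens spaces of prime order}

In this subsection, $p$ is prime. The Tate cohomology $\widehat H^\bullet(G;C)$ of a bounded complex of $\Z G$-modules is a $2$-periodic $\F_p$-vector space. It is invariant under quasi-isomorphisms, has long exact sequences, and vanishes on induced complexes. We regard it as $\Z/2$-graded. For the trivial module $\Z$, it is $\F_p$ in even degree. For $p=2$ and the sign module, it is $\F_2$ in odd degree.

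\begin{definition}
The \emph{homology} of the link $\ell=\overline{\beta}\subset L(p,r)$ is $\LH_N(\ell):=\widehat H^\bullet(G;C_N(\beta))$.
\end{definition}

This is a link invariant by Theorem \ref{thm:invariance}. More generally, for a bounded complex $X$ over $\SB_n$, put $h(X):=\widehat H^\bullet(G;\Tot_N\tPhi_n(X,\dots,X))$. Thus $h(F_\beta)$ is $\LH_N(\overline\beta)$ without the prefactor from \eqref{eq:def}.

\begin{theorem}\label{thm:tate}
The homology $\LH_N$ has the following properties.
\begin{itemize}
\item[(a)] $\LH_N(\ell)$ is finite-dimensional in each degree, and finite-dimensional if $N<\infty$. Its graded Euler characteristic is $P_N(\ell)$.
\item[(b)] For every braid $\beta$, there are $2$-periodic long exact sequences
\begin{gather*}
\cdots\to h(F_\beta B_i)\to h(F_\beta)\to h(F_{\beta\sigma_i})\to\cdots,\\
\cdots\to h(F_{\beta\sigma_i^{-1}})\to h(F_\beta)\to\qq^{-2p}h(F_\beta B_i)\to\cdots.
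\end{gather*}
\item[(c)] If $\ell$ lies in a ball, then $\LH_N(\ell)$ is the $\mathfrak{gl}_N$ or HOMFLYPT homology of $\ell$ over $\F_p$, with $\tq$-degrees reduced modulo $2$ and all other degrees multiplied by $p$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The $R$-module $\HH(X)$ is finitely generated, so the cohomology of $C_N(\beta)$ is a finitely generated abelian group in each degree. For $N<\infty$, we have $d_N\xi_i+\xi_id_N=x_i^N$ on $\HH(X)$, so the total cohomology is finitely generated. This gives the finiteness claims. On finitely generated $\Z G$-modules, $\dim\widehat H^0-\dim\widehat H^1$ is additive and vanishes on finite modules (Herbrand), so it depends only on the rational representation. It agrees with the trace of $g$ on $\Z$ and on $\Z G$, and hence on all such modules.

(b) Let $0\to X'\to X\to X''\to0$ be a termwise split sequence of complexes. Filter $\tPhi_n(X,\dots,X)$ by the number of inputs that lie in $X'$. This filtration is $G$-stable, and its extreme subquotients are $\tPhi_n(X',\dots,X')$ and $\tPhi_n(X'',\dots,X'')$. The other subquotients are induced, because $G$ acts freely on the non-empty proper subsets of $\Z/p$. So there is a long exact sequence relating $h(X')$, $h(X)$ and $h(X'')$.

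Further, $h(\qq X)=\qq^ph(X)$. Replacing $X$ by $\tq X$ shifts $\tPhi_n(X,\dots,X)$ by $\tq^p$ and multiplies $g$ by $(-1)^{p-1}$, so it reverses the parity of $h(X)$. Now apply these facts to the two-term complexes $F_i^{\pm1}$, multiplied by $F_\beta$.

(c) Let $\ell$ be the classical closure of $\gamma\in\Br(m)$. Place this closed braid in a thin neighborhood of a small meridian of the axis, and take its $G$-orbit. In the rotating frame, the $p$ neighborhoods appear as small disks that are rotated rigidly. Hence $\ell$ is the closure in $L(p,r)$ of $\gamma\Delta_m^{-2r}\delta^{-r}\in\Br(pm)$, where $\delta$ is the $m$-cable of $\sigma_1\cdots\sigma_{p-1}$.

Let $E$ be the Rouquier complex of $\Delta_m^{-2r}\delta^{-r}$, and let $X_i\in\SB_m$. Conjugation by $\delta$ permutes the $p$ blocks of strands cyclically, and $\Delta_{pm}^2$ is the product of $\delta^p$ and the full twists on the blocks. By Lemma \ref{lem:slide}, $X_1E\cdots X_pE\,Z_{pm}$ is therefore naturally equivalent to the bimodule having one $X_i$ on each block. We get
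\begin{gather}
\tPhi_{pm}(X_1E,\dots,X_pE)\cong\HH(X_1)\otimes_\Z\dots\otimes_\Z\HH(X_p)
\end{gather}
in $\DD$. The right-hand side is rigid by Proposition \ref{prop:rigid}. Permuting its factors, with Koszul signs for the $\aq$-degree, gives a normalized lift. By Lemmas \ref{lem:normalized} and \ref{lem:lift}, the isomorphism thus holds in $\DD_G$. It follows that $\LH_N(\ell)=\widehat H^\bullet(G;C^{\otimes p})$, where $C$ is the complex \eqref{eq:classical}.

In each degree, $C$ is a bounded complex of free abelian groups of finite rank. So it is a sum of shifts of complexes $\Z$ and $\Z\xrightarrow{k}\Z$. As in (b), the functor $\widehat H^\bullet(G;(-)^{\otimes p})$ is additive, has long exact sequences, and treats shifts as claimed. It sends $\Z$ to $\F_p$. It therefore sends $C'=(\Z\xrightarrow{k}\Z)$ either to zero or to one copy of $\F_p$ in each parity. If $p\nmid k$, then the cohomology of $C'^{\otimes p}$ has order prime to $p$, and we get zero. If $p\mid k$, then $C'^{\otimes p}\otimes\F_p$ has zero differential and a trivial summand. Its Tate cohomology is non-zero, and hence so is that of $C'^{\otimes p}$. In each case, we obtain the cohomology of $C'\otimes\F_p$.
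\end{proof}

\begin{remark}
Every skein triple in $L(p,r)$ is the closure of some $(\beta\sigma_i,\beta\sigma_i^{-1},\beta)$. Indeed, Alexander's procedure of throwing short arcs across the axis can be carried out equivariantly, and it leaves a given braid-like crossing untouched.
\end{remark}

\subsection{Decategorification}

Let $p$ be arbitrary again. The split Grothendieck ring of Soergel bimodules over $\Q$ is the Hecke algebra. We normalize it so that $\sigma_i$ has eigenvalues $q^{-1}$ and $-q$, and then $[F_i]=q\sigma_i$. Let $\chi_\lambda$ be its irreducible characters, with $\chi_{(n)}(\sigma_i)=q^{-1}$. The full twist acts on the representation $\lambda$ by $q^{-2c(\lambda)}$, where $c(\lambda)$ is the sum of the contents $c(\square)$ of its boxes.

Put $v=a^{1/2}q^{-1}$, which means $v=q^N$ for $N<\infty$. The graded Euler characteristic $J(X)$ of $\Tot_\infty\HH(X)$ is the Jones--Ocneanu trace \cite{Kh2}. By Ocneanu's weight formula \cite{Jo}, we have
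\begin{gather}\label{eq:weights}
J=(v/q)^n\sum_{\lambda\vdash n}\dim_\lambda\cdot\,\chi_\lambda,\qquad
\dim_\lambda:=\prod_{\square\in\lambda}\frac{vq^{c(\square)}-v^{-1}q^{-c(\square)}}{q^{\mathrm{hook}(\square)}-q^{-\mathrm{hook}(\square)}}.
\end{gather}

\begin{theorem}\label{thm:euler}
For $\beta\in\Br(n)$, we have
\begin{gather}\label{eq:formula}
P_N(\beta)=v^{\tilde e}\sum_{\lambda\vdash n}\chi_\lambda(\beta)\big|_{q\mapsto q^p}\cdot q^{-2rc(\lambda)}\dim_\lambda.
\end{gather}
In particular, $v^{-p}P_N(\ell_+)-v^pP_N(\ell_-)=(q^{-p}-q^p)P_N(\ell_0)$ for every skein triple.
\end{theorem}

\begin{proof}
Adding $d_N$ to the differential does not change alternating traces, so we may assume $N=\infty$. We work over $\Q$ and extend $\tPhi_n$ to all Soergel bimodules. Let $T(X)$ be the character of $\Tot_\infty\tPhi_n(X,\dots,X)$.

When $X$ is a direct sum or a complex, only constant tuples of summands contribute to the trace of $g$. So $T$ is additive, with $T(\qq X)=q^pT(X)$ and $T(\tq X)=(-1)^p(-1)^{p-1}T(X)=-T(X)$. Thus $T$ is a functional on the Hecke algebra that is semilinear for $q\mapsto q^p$, and by Lemma \ref{lem:conj} it is a trace. We have to show that it is obtained from $X\mapsto J(XZ_n)$ by substituting $q\mapsto q^p$ in the factors $\chi_\lambda([X])$.

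Let $B=R\otimes_{R^I}R$ be the merge-split bimodule of a parabolic subgroup $I\subset W$, and let $\kappa(q)$ be the graded rank of $R$ over $R^I$. Then $[B]/\kappa(q)$ is an idempotent whose characters are Kostka numbers. These classes therefore span the cocenter over $\Q(q)$, and it suffices to prove
\begin{gather}\label{eq:goal}
T(B)=\frac{\kappa(q^p)}{\kappa(q)}\,J(BZ_n).
\end{gather}

Fix a $\tq$-degree and an $\aq$-degree. In these degrees, let $M$ be the cohomology of $\Phi_n(B,\dots,B)$, and let $\overline M$ be that of $\HH(BZ_n)$. The ring $\OO=R\otimes_{R^I}\dots\otimes_{R^I}R$, with $p$ factors, acts on $M$ by left multiplication on the inputs. The action of $g$ is semilinear for the cyclic permutation of these factors. Now $\OO$ is free over its first factor, and $B\cdots B=\OO\otimes_RB$. Hence
\begin{gather}\label{eq:induced}
M=\OO\otimes_R\overline M.
\end{gather}

Let $m_k\colon M\to\overline M$ be induced by applying the multiplication $B\to R$ to all inputs but the $k$th. On the summand of \eqref{eq:induced} given by a basis element $1\otimes f_2\otimes\dots\otimes f_p$, it multiplies $B$ by $f_2\cdots f_k$ on the left and by $f_{k+1}\cdots f_p$ on the right. The left and right actions of $R$ on the Rouquier complex of a pure braid are homotopic, so the two actions on $B$ agree on $\overline M$. Hence all $m_k$ equal the quotient map $M\to M\otimes_\OO R=\overline M$, where $\OO\to R$ is multiplication.

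The equivariant structure gives a map $\Phi_n(X,R,\dots,R)\to\Phi_n(R,X,R,\dots,R)$. This is an automorphism of the rigid complex $\HH(XZ_n)$ that is trivial on $\varepsilon$, so it is the identity. By naturality, $m_2g=m_1$. That is, $g$ acts trivially on $M\otimes_\OO R$.

By \eqref{eq:induced}, we have $\Tor^\OO_{>0}(M,R)=0$. So $\Tor^\OO_\bullet(M,\Q)=\Tor^R_\bullet(\overline M,\Q)$, with trivial action of $G$. An equivariant minimal free resolution of $M$ now gives
\begin{gather}
\tr(g\mid M)=\tr(g\mid\OO)\,\frac{\qdim\,\overline M}{\qdim\,R}.
\end{gather}
Finally, a homogeneous basis of $R$ over $R^I$ gives a basis of $\OO$ over $R^I$ that $g$ permutes. So $\tr(g\mid\OO)=\kappa(q^p)\,\qdim\,R^I$, and \eqref{eq:goal} follows.
\end{proof}

\begin{example}
Let $p$ be prime and $N<\infty$. By Theorem \ref{thm:tate}(c), the unknot has homology $\qq^{p(1-N)}\F_p[x]/(x^N)$ with $\deg x=\qq^{2p}$. The core of a Heegaard solid torus is the closure of $1\in\Br(1)$. Its complex has cohomology $\qq^{1-N}\Z[x]/(x^N)$ with $\deg x=\qq^2$, on which $G$ acts trivially by \eqref{eq:formula}. So its homology is $\qq^{1-N}\F_p[x]/(x^N)$.
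\end{example}

\subsection{The Kauffman bracket skein module}

Let $\mathrm{K}(Y)$ be the Kauffman bracket skein module of $Y$ over $\Z[A^{\pm1}]$. Write $L(p,r)=V\cup V'$, where $V'$ is a neighborhood of the image of the axis, and the solid torus $V$ is parametrized by the rotating frame. The module $\mathrm{K}(V)$ has a basis $S_0,S_1,\dots$, given by the closures of the Jones--Wenzl idempotents. By \cite{HP}, the images of $S_0,\dots,S_{\lfloor p/2\rfloor}$ form a basis of $\mathrm{K}(L(p,r))$. Put $A=u^p$, $q=u^{-2}$ and $\eta=(-1)^{r+1}$.

\begin{theorem}\label{thm:skein}
There is a $\Z[A^{\pm1}]$-linear map
\begin{gather}
\mathrm{ev}\colon\mathrm{K}(L(p,r))\to\Z[u^{\pm1}],\qquad S_k\mapsto\eta^ku^{rk(k+2)}\,\frac{u^{2k+2}-u^{-2k-2}}{u^2-u^{-2}}\quad(k\geq0).
\end{gather}
For $\beta\in\Br(n)$ with exponent sum $e$ and blackboard framing, we have
\begin{gather}\label{eq:kauffman}
P_2(\beta)=\eta^nu^{-3(pe+rn^2)}\,\mathrm{ev}\big([\overline\beta]\big).
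\end{gather}
If $p$ is prime, then $\mathrm{ev}$ is injective. Hence the graded Euler characteristic of $\LH_2(\ell)$ determines the skein class of $\ell$, up to the framing factor in \eqref{eq:kauffman}.
\end{theorem}

\begin{proof}
We first check that $\mathrm{ev}$ descends from $\mathrm{K}(V)$. Identify $\mathrm{K}(V)$ with the antisymmetric Laurent polynomials via $S_{j-1}\mapsto x^j-x^{-j}$. By \cite{FG}, the curve $(k,l)$ on $\partial V$ acts as $e_{k,l}+e_{-k,-l}$, where the operators
\begin{gather}
e_{k,l}\,x^j=(-1)^lA^{-kl-2lj}x^{j+k}
\end{gather}
span a quantum torus. Here, for $k>0$, the curve $(k,l)$ is the closure of $(\sigma_1\cdots\sigma_{k-1})^{-l}$. So the meridian of $V'$ is $(p,r)$, and any $(k,l)$ with $rk-pl=1$ is a longitude of $V'$.

In the same way, $\mathrm{K}(V')$ is the antisymmetric part of the right module over the quantum torus with one generator $\phi$ and one relation $\phi\,e_{p,r}=-\phi$. The empty skein is $\phi\,(e_{k,l}-e_{-k,-l})$. Further, $\mathrm{K}(L(p,r))$ is the tensor product of $\mathrm{K}(V')$ and $\mathrm{K}(V)$ over the skein algebra of the torus. Now the functional $\phi(x^j):=\eta^ju^{rj^2}$ satisfies $\phi\,e_{p,r}=(-1)^r\eta^p\phi=-\phi$. Hence the functional
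\begin{gather}
\phi\,(e_{k,l}-e_{-k,-l})\colon x^j\mapsto(-1)^l\eta^ku^k\cdot\eta^ju^{rj^2}(u^{2j}-u^{-2j})
\end{gather}
descends from $\mathrm{K}(V)$ to $\mathrm{K}(L(p,r))$. It is a non-zero multiple of $\mathrm{ev}$.

For $N=2$, only the partitions $\lambda=(\frac{n+k}2,\frac{n-k}2)$ contribute to \eqref{eq:formula}. For these, $\dim_\lambda$ is the quantum integer $[k+1]$, and $4c(\lambda)=k(k+2)+n^2-4n$. On the other hand, in $\mathrm{K}(V)$ we have $[\overline\beta]=A^{-e}\sum_k\chi_\lambda(\beta)|_{q\mapsto q^p}\,S_k$. Comparing exponents gives \eqref{eq:kauffman}.

It remains to prove injectivity. Put $f(j)=rj^2+2j$. We have to show that the elements
\begin{gather}
y_j:=u^{f(j)}-u^{f(-j)},\qquad1\leq j\leq\lfloor p/2\rfloor+1,
\end{gather}
are linearly independent over $\Q(A)$. For $p=2$, the exponents in $y_1$ are odd and those in $y_2$ are even, so this is clear.

For odd $p$, the function $f$ takes $(p+1)/2$ values modulo $p$. So the monomials $u^{f(j)}$, for $j\in\Z$, span a space of this dimension, and it suffices to show that they all lie in the span $Y$ of the $y_j$. Let $m=(p-1)/2$. Since $m+1=p-m$, the element $y_{m+1}$ equals $A^2u^{f(-m)}-A^{-2}u^{f(m)}$ up to a power of $A$. Together with $y_m$, this shows that $u^{f(m)}\in Y$. Whether $u^{f(j)}\in Y$ depends only on $j\in\F_p$. This condition is preserved by $j\mapsto-j$, thanks to $y_1,\dots,y_m$. It is also preserved by $j\mapsto-j-2r^{-1}$, which fixes $f$ modulo $p$. The composite of these two maps is a non-trivial translation of $\F_p$, so the condition holds for all $j$.
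\end{proof}

\end{document}
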